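\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\DeclareMathOperator{\bx}{box}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\title{Boxicity of degenerate graphs \\ and the acyclic chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{boxicity} of a graph is the least dimension in which it is an intersection graph of axis-parallel boxes. Scott and Wood asked how large the boxicity of a $k$-degenerate graph of maximum degree $\Delta$ can be. We prove that it is always $O(k\log\Delta)$. This bound has the correct order whenever $k\le\Delta\le 2^k$, and it is within a factor $O((\log\log\Delta)^2)$ of the truth whenever $10\log\log\Delta\le k\le\Delta$. We then prove that the largest boxicity of a graph with acyclic chromatic number at most $a$ is $\Theta(a^2)$. Thus the quadratic upper bound of Esperet and Joret is optimal up to a constant factor, even for bipartite graphs.
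\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background: Boxicity and degeneracy}
A \emph{box} in $\mathbb R^b$ is a product of $b$ closed intervals. The \emph{boxicity} $\bx(G)$ of a graph $G$, introduced by Roberts \cite{Roberts}, is the least $b$ for which the vertices of $G$ can be assigned boxes in $\mathbb R^b$ so that two boxes meet exactly when their vertices are adjacent. Boxicity is closely tied to the dimension of posets. For example, Adiga, Bhowmick, and Chandran \cite{ABC} proved that a poset with comparability graph $G$ has dimension $O(\bx(G)+1)$.

For graphs of maximum degree $\Delta$, Chandran, Francis, and Sivadasan \cite{CFS} proved that $\bx(G)\le 2\Delta^2$. A theorem of F\"uredi and Kahn \cite{FK} on posets was used in \cite{ABC} to lower this to $O(\Delta\log^2\Delta)$, and Scott and Wood \cite{SW} lowered it again to $\Delta\log^{1+o(1)}\Delta$. In the other direction, the random posets of Erd\H{o}s, Kierstead, and Trotter \cite{EKT} give the following.

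\begin{theorem}[\cite{ABC,EKT}]
\label{thm:EKT}
There is a constant $c>0$ such that for every $\Delta\ge2$, some graph of maximum degree at most $\Delta$ has boxicity at least $c\Delta\log\Delta$.
\end{theorem}

A graph is \emph{$k$-degenerate} if each of its nonempty subgraphs has a vertex of degree at most $k$. Degeneracy alone does not bound boxicity, but Adiga, Chandran, and Mathew \cite{ACM} showed that a $k$-degenerate graph on $n$ vertices has boxicity $O(k\log n)$. Scott and Wood \cite{SW} asked what happens when the maximum degree is bounded in place of $n$.

\begin{question}[\cite{SW}]
\label{q:SW}
What is the maximum boxicity $b(k,\Delta)$ of a $k$-degenerate graph with maximum degree at most $\Delta$?
\end{question}

\subsection{Background: Acyclic chromatic number}
A proper coloring of $G$ is \emph{acyclic} if every cycle receives at least three colors. The \emph{acyclic chromatic number} $\chi_a(G)$ is the least number of colors in such a coloring. Unlike degeneracy, this parameter bounds boxicity on its own, as Esperet and Joret showed.

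\begin{theorem}[\cite{EJ}]
\label{thm:EJ}
If $a\ge2$ and $\chi_a(G)\le a$, then $\bx(G)\le a(a-1)$.
\end{theorem}

Theorem \ref{thm:EJ} has been used to bound the boxicity of graphs on surfaces and of graphs with an excluded minor; see \cite{Esperet,EJ}, and see \cite{EW} for related bounds in terms of generalized coloring numbers. Its proof spends two dimensions on each pair of color classes, and one might expect that a single dimension could serve many pairs. To our knowledge, no lower bound of larger order than $a\log a$ has appeared.

\subsection{Our results}
In Section \ref{sec:upper}, we replace $n$ by $\Delta$ in the bound of \cite{ACM}.

\begin{theorem}
\label{thm:upper_intro}
If $G$ is a $k$-degenerate graph of maximum degree $\Delta\ge2$, then
\[\bx(G)=O(k\log\Delta).\]
\end{theorem}

By \cite{ABC}, the same bound holds for the dimension of every poset with comparability graph $G$. When $k=\Delta$, it meets the lower bound of Theorem \ref{thm:EKT}.

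In Section \ref{sec:lower}, we show that Theorem \ref{thm:upper_intro} is sharp over a much wider range.

\begin{theorem}
\label{thm:lower_intro}
\leavevmode
\begin{enumerate}
\item If $2\le k\le\Delta\le2^k$, then $b(k,\Delta)=\Theta(k\log\Delta)$.
\item If $\Delta$ is sufficiently large and $10\log\log\Delta\le k\le\log_2\Delta$, then
\[b(k,\Delta)=\Omega\left(\frac{k\log\Delta}{\log k\,\log\log\Delta}\right).\]
\end{enumerate}
\end{theorem}

This answers Question \ref{q:SW} up to a constant factor when $\Delta\le2^k$. For larger $\Delta$ our answer is incomplete: part (2) leaves a factor of $\log k\,\log\log\Delta$, and we prove no matching lower bound for $k<10\log\log\Delta$.

In Section \ref{sec:acyclic}, we determine the order of growth of boxicity in terms of the acyclic chromatic number.

\begin{theorem}
\label{thm:acyclic_intro}
For every $k\ge2$, there is a bipartite $k$-degenerate graph $G$ with
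\[\chi_a(G)\le2k\qquad\text{and}\qquad\bx(G)\ge k^2/512.\]
Consequently, the maximum boxicity of a graph with $\chi_a(G)\le a$ is $\Theta(a^2)$.
\end{theorem}

In particular, one cannot replace $\Delta$ by $\chi_a(G)$ in Theorem \ref{thm:upper_intro}. The proof of Theorem \ref{thm:acyclic_intro} treats the coordinates of a box representation as voters, and it combines Ramsey's theorem with a lemma on stable committees.

\subsection{Notation and preliminaries}
All graphs are finite and simple, $\log$ is the natural logarithm, and all implied constants are absolute. We write $[n]=\{1,\dots,n\}$, and $N[x]$ is the closed neighborhood of a vertex $x$. A linear order on $V(G)$ \emph{separates $y$ from $x$} if $y$ strictly precedes every vertex of $N[x]$. We use the following standard translation between boxes and orders.

\begin{lemma}
\label{lem:orders}
Let $G$ be a graph.
\begin{enumerate}
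\item Suppose that there are $t$ linear orders on $V(G)$ such that for any two distinct nonadjacent vertices, some order separates one of them from the other. Then $\bx(G)\le t$.
\item There are $2\bx(G)$ linear orders on $V(G)$ such that for every ordered pair $(x,y)$ of distinct nonadjacent vertices, some order separates $y$ from $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $\pi(v)$ be the position of $v$ in one of the orders, and in the corresponding coordinate give $v$ the interval $[\min_{u\in N[v]}\pi(u),\pi(v)]$. The intervals of two adjacent vertices both contain the position of the earlier one. If the order separates $y$ from $x$, then the intervals of $x$ and $y$ are disjoint.

For (2), take two orders for each coordinate of a representation: by increasing right endpoint and by decreasing left endpoint, with ties broken arbitrarily. If the interval of $y$ lies entirely to the left of that of $x$, then the first order separates $y$ from $x$. If it lies entirely to the right, then the second one does.
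\end{proof}

\section{The boxicity of degenerate graphs}
\label{sec:upper}

We prove the following explicit form of Theorem \ref{thm:upper_intro}.

\begin{theorem}
\label{thm:upper}
If $G$ is a $k$-degenerate graph of maximum degree $\Delta\ge2$, then
\[\bx(G)\le 2\lceil 64e(8k+2)\log(\Delta+1)\rceil+1.\]
\end{theorem}

Throughout this section, $G$ is such a graph and $L=\lceil\log_2\Delta\rceil+2$. We first arrange $V(G)$ in levels so that each vertex has few neighbors on or above its own level. Repeatedly deleting all vertices of small degree achieves this \cite{BE}, but it may leave edges between distant levels. We need every edge to be short as well.

\begin{lemma}
\label{lem:levels}
There is a function $h:V(G)\to\{0,1,2,\dots\}$ such that
\begin{enumerate}
\item each vertex $v$ has at most $8k$ neighbors $u$ with $h(u)\ge h(v)$;
\item $|h(u)-h(v)|\le L$ for each edge $uv$.
\end{enumerate}
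\end{lemma}
\begin{proof}
Begin with $h=0$. As long as some vertex $v$ violates (1) or has a neighbor $u$ with $h(u)>h(v)+L$, increase $h(v)$ by one. It suffices to show that this process stops.

At a given moment, let $U_i=\{v:h(v)\ge i\}$ and $n_i=|U_i|$. The sets $U_i$ only grow during the process. By considering the step at which a vertex $v\in U_{i+1}$ left level $i$, we see that $v$ has more than $8k$ neighbors in $U_i$ or has a neighbor in $U_{i+L+1}$. Since $G[U_i]$ has at most $kn_i$ edges,
\[n_{i+1}\le \tfrac14n_i+\Delta n_{i+L+1}.\]
Let $Z=\sum_{i\ge0}2^in_i$, which is a finite sum. Multiplying the inequality by $2^{i+1}$ and summing over $i\ge0$ gives
\[Z-|V(G)|\le\tfrac12Z+\Delta2^{-L}Z\le\tfrac34Z.\]
Hence $Z\le4|V(G)|$ at all times. Every step increases the integer $Z$, so the process stops.
\end{proof}

Fix such a function $h$. For $x\in V(G)$, let
\[N^+[x]=\{u\in N[x]:h(u)\ge h(x)\}.\]
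Write $d=\Delta+1$ and $r=\min\{8k+1,d\}$, so that $1\le|N^+[x]|\le r$.

We next color $V(G)$ so that each set $N^+[x]$ is rainbow, and we isolate single colors in these sets with a fixed family of color sets. F\"uredi and Kahn \cite{FK} used a related coloring step for posets. Bradshaw, Clow, and Xu \cite[Lemmas 3.1 and 3.2]{BCX} used rainbow out-neighborhoods and an isolating family for injective edge colorings. Their family works for all $r$-sets of colors, and its size is quadratic in $r$. We use a smaller family that works for almost all $r$-sets, and we choose the coloring afterwards so as to avoid the exceptions. For this we need the Lov\'asz Local Lemma.

\begin{lemma}[\cite{EL}; see \cite{AS}]
\label{lem:LLL}
Consider finitely many events, each of probability at most $p$ and each mutually independent of all but fewer than $D$ of the others. If $epD\le1$, then the probability that none occurs is positive.
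\end{lemma}

\begin{lemma}
\label{lem:coloring}
Let $M=d^6$ and $t=\lceil64e(r+1)\log d\rceil$. There are a coloring $\psi:V(G)\to[M]$ and sets $P_i\subseteq[M]$ and $Q_i\subseteq\mathbb Z_{L+1}$, for $i\in[t]$, such that the following hold for every $x\in V(G)$.
\begin{enumerate}
\item The coloring $\psi$ is injective on $N^+[x]$.
\item For all $c\in[M]$ and all distinct $\alpha,\beta\in\mathbb Z_{L+1}$, some $i\in[t]$ satisfies
\[c\in P_i,\qquad P_i\cap\psi(N^+[x])\subseteq\{c\},\qquad\alpha\in Q_i,\qquad\beta\notin Q_i.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put each color in each $P_i$ with probability $\frac1{r+1}$ and each residue in each $Q_i$ with probability $\frac12$, making all choices independently. Call $S\subseteq[M]$ \emph{bad} if (2) fails with $S$ in place of $\psi(N^+[x])$. When $|S|\le r$, a given index $i$ works for a given triple $(c,\alpha,\beta)$ with probability at least
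\[\frac1{4(r+1)}\left(1-\frac1{r+1}\right)^r\ge\frac1{4e(r+1)}.\]
Since $L+1\le d^2$, there are at most $d^{10}$ triples. So $S$ is bad with probability at most $d^{10}d^{-16}=d^{-6}$. Let $f_s$ be the proportion of $s$-subsets of $[M]$ that are bad. The expectation of $f_1+\dots+f_r$ is at most $d^{-5}$. We may therefore fix the sets $P_i$ and $Q_i$ so that $f_s\le d^{-5}$ for every $s\in[r]$.

Now choose the colors $\psi(v)$ independently and uniformly from $[M]$. Let $B_x$ be the event that (1) or (2) fails at $x$. Conditional on (1), the set $\psi(N^+[x])$ is uniform among the subsets of its size. Hence
\[\Pr(B_x)\le\binom d2\frac1M+d^{-5}\le d^{-4}.\]
The event $B_x$ depends only on the colors in $N[x]$, so it is mutually independent of all but at most $\Delta^2<d^2$ of the other events. As $ed^{-2}\le1$, Lemma \ref{lem:LLL} gives the required coloring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
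Take $\psi$, $P_i$, and $Q_i$ from Lemma \ref{lem:coloring}, and write $\bar h(v)$ for the residue of $h(v)$ modulo $L+1$. For $i\in[t]$, let
\[V_i=\{v\in V(G):\psi(v)\in P_i\text{ and }\bar h(v)\in Q_i\}.\]
We define $2t+1$ linear orders on $V(G)$. One of them lists all vertices by decreasing $h$. For each $i\in[t]$, two more orders list $V_i$ by decreasing $h$ and then list the remaining vertices arbitrarily. These two orders break ties within $V_i$ in opposite ways.

Let $x$ and $y$ be distinct nonadjacent vertices, named so that $h(y)\ge h(x)$. By Lemma \ref{lem:orders}(1), it suffices to separate $y$ from $x$. If $h(y)>h(x)+L$, then the first order does this, by Lemma \ref{lem:levels}(2). We may thus assume that $y$, like every vertex of $N^+[x]$, has its level in $[h(x),h(x)+L]$.

Let $c=\psi(y)$ and $\alpha=\bar h(y)$. At most one vertex $z\in N^+[x]$ has color $c$. If $z$ exists and $h(z)\ne h(y)$, let $\beta=\bar h(z)$; then $\beta\ne\alpha$, since the two levels differ by at most $L$. Otherwise, let $\beta$ be any residue other than $\alpha$. Let $i$ be given by Lemma \ref{lem:coloring}(2), so that $y\in V_i$.

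Consider a vertex $u\in N[x]$. If $u\notin V_i$ or $h(u)<h(x)$, then $y$ precedes $u$ in both orders associated with $i$. In the remaining case $u\in N^+[x]\cap V_i$, which forces $u=z$ and $h(z)=h(y)$. Since $z\ne y$, one of the two orders puts $y$ before $z$. Hence one of the two orders separates $y$ from $x$.
\end{proof}

\section{Lower bounds for degenerate graphs}
\label{sec:lower}

We prove Theorem \ref{thm:lower_intro} using incidence graphs of random hypergraphs. As in \cite{EKT}, we take a union bound over all families of orders.

Given $t$ linear orders on $[M]$, we say that a sequence $z_1,\dots,z_k\in[M]$ \emph{covers} an element $y\in[M]$ if there is no order in which $y$ strictly precedes all of $z_1,\dots,z_k$. A number $p\in(0,1]$ is \emph{$(t,k)$-admissible} if for every $M$ and every $t$ linear orders on $[M]$, independent uniform elements $y,z_1,\dots,z_k\in[M]$ satisfy
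\[\Pr(z_1,\dots,z_k\text{ covers }y)\ge p.\]

\begin{lemma}
\label{lem:transfer}
If $p$ is $(t,k)$-admissible and $\Delta\ge19tk^2p^{-3}$, then $b(k,\Delta)>t/2$.
\end{lemma}
\begin{proof}
Let $M=\lceil2k/p\rceil\le3k/p$ and $m=\lceil2tM^2/p\rceil$, so that $k\le m\le\Delta$. For a fixed family of $t$ orders on $[M]$, call a sequence in $[M]^k$ a \emph{witness} if it covers some element that does not occur in it. A uniform sequence is a witness with probability at least $p-k/M\ge p/2$. Choose $m$ uniform sequences independently. The probability that some family of $t$ orders has no witness among them is at most
\[(M!)^te^{-mp/2}<1.\]
Fix $m$ sequences that include a witness for every family.

Let $G$ be the bipartite graph that joins each of these $m$ sequences to its entries in $[M]$. Then $G$ is $k$-degenerate and has maximum degree at most $\Delta$. If $\bx(G)\le t/2$, then Lemma \ref{lem:orders}(2) gives $t$ orders, repeated if necessary, whose restrictions to $[M]$ have no witness among our sequences. This is a contradiction.
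\end{proof}

We give two admissible values of $p$. The first is useful when $t$ is at most quadratic in $k$.

\begin{lemma}
\label{lem:harris}
If $k\ge12$ and $t\le k^2/48$, then $\frac12e^{-4t/k}$ is $(t,k)$-admissible.
\end{lemma}
\begin{proof}
First sample a Poisson number of uniform elements, with mean $k/2$, in place of exactly $k$. Then the elements of $[M]$ appear in the sample independently. If $y$ has position $j$ in some order, then the sample contains an element in position at most $j$ with probability $1-e^{-kj/(2M)}$. These events are increasing in the sampled set. By Harris's inequality (see \cite{AS}), the probability that a fixed $y$ is covered is at least the product of their probabilities over the $t$ orders. By Jensen's inequality, a uniform $y$ is therefore covered with probability at least
\[\exp\Bigl(\frac tM\sum_{j=1}^M\log\bigl(1-e^{-kj/(2M)}\bigr)\Bigr)
\ge\exp\Bigl(t\int_0^\infty\log\bigl(1-e^{-ku/2}\bigr)\,du\Bigr)
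=e^{-\pi^2t/(3k)}\ge e^{-4t/k}.\]
By the Chernoff bound, the Poisson variable exceeds $k$ with probability at most $(e/4)^{k/2}\le e^{-k/6}$. So exactly $k$ samples cover $y$ with probability at least $e^{-4t/k}-e^{-k/6}\ge\frac12e^{-4t/k}$.
\end{proof}

For larger $t$, we repeatedly halve the set of orders in which $y$ still comes first. Pigeonhole arguments of this kind are familiar from the study of suitable families of permutations \cite{Kierstead,Spencer}.

\begin{lemma}
\label{lem:halving}
There is a constant $C$ such that if $t\ge k\ge\max\{4,2\log_2t+2\}$, then $\exp(-C\frac tk\log k\log t)$ is $(t,k)$-admissible.
\end{lemma}
\begin{proof}
For a sequence $Z$, let $T(y,Z)$ be the set of orders in which $y$ strictly precedes every entry of $Z$. Call $Z$ \emph{$(\delta,\tau)$-good} if there are a set $A\subseteq[M]$ with $|A|\ge\delta M$ and a set $T$ of at most $\tau$ orders such that $T(y,Z)\subseteq T$ for all $y\in A$. We will twice use the fact that a random variable in $[0,1]$ with mean at least $\frac12$ is at least $\frac14$ with probability at least $\frac14$.

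Let $s=\lfloor\log_2t\rfloor+1\le k/2$ and $\tau_0=4t/k\le t$. Let $Z$ consist of the first $k-s$ samples. By symmetry, $\mathbb E|T(y,Z)|\le t/(k-s+1)\le\tau_0/2$, so $|T(y,Z)|\le\tau_0$ with probability at least $\frac12$. Hence with probability at least $\frac14$ over $Z$, this inequality holds for at least a quarter of all $y$. There are at most $(et/\tau_0)^{\tau_0}\le k^{\tau_0}$ sets of at most $\tau_0$ orders. So in this event, $Z$ is $(\frac14k^{-\tau_0},\tau_0)$-good.

Now suppose that the current sequence is $(\delta,\tau)$-good, with sets $A$ and $T$. The next sample $z$ lies in $A$ with probability at least $\delta$. For independent uniform $y,z\in A$, symmetry shows that with probability at least $\frac12$, the element $y$ strictly precedes $z$ in at most half of the orders of $T$. So for at least a quarter of the elements $z\in A$, this holds for at least a quarter of the elements $y\in A$. Since $T$ has at most $2^\tau$ subsets, the extended sequence is $(\frac14\delta2^{-\tau},\tau/2)$-good with probability at least $\delta/4$.

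Apply this to each of the last $s$ samples. The density parameter stays at least
\[\delta_*=4^{-s-1}(4k)^{-\tau_0}.\]
At the end $\tau=\tau_02^{-s}<1$, so every element of $A$ is covered. Thus a uniform $y$ is covered with probability at least $(\delta_*/4)^{s+1}$. Finally,
\[(s+1)\log(4/\delta_*)=O\Bigl(\frac tk\log k\log t+\log^2t\Bigr),\]
and the second term is absorbed by the first because $\log t=\log k+\log(t/k)=O(\frac tk\log k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower_intro}]
The upper bound in (1) is Theorem \ref{thm:upper_intro}. If $k<12$ or $\Delta<k^8$, then $\log\Delta=O(\log k)$, and the lower bound follows from Theorem \ref{thm:EKT}, applied with maximum degree $k$. Otherwise, let $t=\lfloor\frac1{48}k\log\Delta\rfloor$, so that $1\le t\le k^2/48$. By Lemma \ref{lem:harris}, $p=\frac12\Delta^{-1/12}$ is $(t,k)$-admissible. Since
\[19tk^2p^{-3}\le4k^4\Delta^{1/4}\le\Delta,\]
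Lemma \ref{lem:transfer} gives $b(k,\Delta)>t/2$.

For (2), let $c=1/(8C)$, with $C$ as in Lemma \ref{lem:halving}, and let
\[t=\left\lfloor\frac{ck\log\Delta}{\log k\,\log\log\Delta}\right\rfloor.\]
For large $\Delta$ we have $k\le t\le\log^2\Delta$, and hence $2\log_2t+2\le10\log\log\Delta\le k$. Lemma \ref{lem:halving} shows that $p=\Delta^{-1/4}$ is $(t,k)$-admissible. As $19tk^2\le\Delta^{1/4}$ for large $\Delta$, Lemma \ref{lem:transfer} again gives $b(k,\Delta)>t/2$.
\end{proof}

\section{The boxicity of graphs with bounded acyclic chromatic number}
\label{sec:acyclic}

To prove Theorem \ref{thm:acyclic_intro}, we first need a statement about elections. Let $X_1,\dots,X_k$ be disjoint nonempty finite sets of \emph{candidates}. Suppose that each of $t$ \emph{voters} ranks all candidates in a linear order. A \emph{committee} is a possibly empty set $W$ with at most one candidate from each class $X_c$. A voter \emph{prefers $x$ to $W$} if the voter ranks $x$ strictly above every member of $W$.

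For committees of size $k$ with no class constraint, Jiang, Munagala, and Wang \cite{JMW} showed that one can ensure that every candidate is preferred to the committee by only $O(t/k)$ voters. They did so by repeatedly rounding the stable lotteries of \cite{CJMW}. We adapt their rounding argument to our constraint, with a Nash equilibrium supplying the lottery.

\begin{lemma}
\label{lem:round}
Let $J\subseteq[k]$ be nonempty, let $U$ be a nonempty set of voters, and let $0<p\le1$. There are a committee $W\subseteq\bigcup_{c\in J}X_c$, a set $U'\subseteq U$, and numbers $u_c\ge0$ for $c\in J$, such that
\[|W|\le2pk,\qquad|U'|\le|U|/4,\qquad\sum_{c\in J}u_c\le|U|/p,\]
and for all $c\in J$ and $x\in X_c$, at most $8u_c$ voters in $U\setminus U'$ prefer $x$ to $W$.
\end{lemma}
\begin{proof}
Consider the following finite game. Each player $c\in J$ picks a candidate $x_c\in X_c$. A random committee $R$ then includes each $x_c$ independently with probability $p$. The payoff of player $c$ is the expected number of voters in $U$ who prefer $x_c$ to $R\setminus X_c$. By Nash's theorem \cite{Nash}, the game has an equilibrium in mixed strategies. Let $u_c$ be the payoff of $c$ at this equilibrium, and from now on let $R$ be the resulting random committee.

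For each voter, at most one $x_c\in R$ is preferred to $R\setminus X_c$. The event $x_c\in R$ is independent of $x_c$ and $R\setminus X_c$, so $p\sum_{c\in J}u_c\le|U|$. Also, no player gains by switching to a fixed candidate. Hence for $c\in J$ and $x\in X_c$,
\begin{equation}
\label{eqn:nash}
\sum_{i\in U}\Pr(i\text{ prefers }x\text{ to }R)\le\sum_{i\in U}\Pr(i\text{ prefers }x\text{ to }R\setminus X_c)\le u_c.
\end{equation}

Number the ranks of each voter $1,2,\dots$ from worst to best. Let $\rho_i(W)$ be the largest rank that voter $i$ gives to a member of $W$, with $\rho_i(\emptyset)=0$. Call $i$ \emph{unhappy} with $W$ if $\Pr(\rho_i(R)\le\rho_i(W))<\frac18$. Each voter is unhappy with the outcome of $R$ with probability less than $\frac18$. By Markov's inequality, the probability that more than $|U|/4$ voters of $U$ are unhappy is less than $\frac12$, and the probability that $|R|>2pk$ is at most $\frac12$. Let $W$ be an outcome for which neither happens, and let $U'$ consist of the voters of $U$ who are unhappy with $W$.

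If a voter in $U\setminus U'$ prefers $x$ to $W$, then this voter prefers $x$ to $R$ with probability at least $\frac18$. By (\ref{eqn:nash}), there are at most $8u_c$ such voters when $x\in X_c$.
\end{proof}

\begin{lemma}
\label{lem:committee}
There are a committee $W$ and an index $c\in[k]$ such that each $x\in X_c$ is preferred to $W$ by at most $256t/k$ voters.
\end{lemma}
\begin{proof}
Let $U_0$ be the set of all voters, and let $J_0=[k]$. For $s=0,1,\dots$, while $U_s\ne\emptyset$, apply Lemma \ref{lem:round} to $J_s$ and $U_s$ with $p=2^{-s-3}$. This gives a committee $W_s$, a set $U_{s+1}$ of voters, and numbers $u_{c,s}$. Obtain $J_{s+1}$ from $J_s$ by deleting the classes that meet $W_s$.

We have $\sum_s|W_s|\le k/2$, so each $J_s$ has at least $k/2$ elements. We also have $|U_s|\le4^{-s}t$, so the process ends. The union $W=\bigcup_sW_s$ is a committee. If $J$ is the final set of unused classes, then
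\[\sum_{c\in J}\sum_s8u_{c,s}\le8\sum_{s\ge0}2^{s+3}4^{-s}t=128t.\]
Thus some $c\in J$ has $\sum_s8u_{c,s}\le256t/k$. Every voter belongs to some set $U_s\setminus U_{s+1}$, and a voter who prefers $x$ to $W$ also prefers $x$ to $W_s$. The lemma follows.
\end{proof}

We now build a graph in stages, so that any committee formed at one stage acquires common neighbors at the next.

\begin{proof}[Proof of Theorem \ref{thm:acyclic_intro}]
By Ramsey's theorem, there is an integer $N$ such that every coloring of the pairs from $\{2,\dots,N\}$ with $2^{k^4}$ colors has a homogeneous set of size $2k+1$. We construct a graph $G$ with vertex classes $X_1,\dots,X_k,Y_1,\dots,Y_k$, all initially empty. For $n=1,\dots,N$, \emph{stage $n$} consists of the following two steps.
\begin{enumerate}
\item For each $j\in[k]$ and each set $W\subseteq X_1\cup\dots\cup X_k$ of existing vertices with at most one vertex in each class, add a new vertex $y(n,j,W)$ to $Y_j$ and join it to every vertex of $W$.
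\item For each $c\in[k]$ and each tuple $(z_1,\dots,z_k)\in Y_1\times\dots\times Y_k$ of existing vertices, add a new vertex to $X_c$ and join it to $z_1,\dots,z_k$.
\end{enumerate}
The set $W=\emptyset$ is allowed, so all classes are nonempty after stage $1$.

The graph $G$ is bipartite. When a vertex is added, it has at most $k$ neighbors, and they lie in distinct classes. Hence $G$ is $k$-degenerate. Moreover, the newest vertex of any cycle and its two neighbors on the cycle lie in three distinct classes. Therefore the $2k$ classes form an acyclic coloring.

Let $t=2\bx(G)$, and suppose for a contradiction that $t<k^2/256$. Let $\prec_1,\dots,\prec_t$ be the orders from Lemma \ref{lem:orders}(2). For $x\in X_1\cup\dots\cup X_k$, let $m_i(x)$ be the first vertex of $N[x]$ in the order $\prec_i$, where the neighborhood is taken in the whole graph $G$. We regard each $i\in[t]$ as a voter who ranks $x$ above $x'$ whenever $m_i(x')\prec_im_i(x)$, with ties broken arbitrarily.

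For each $n\in\{2,\dots,N\}$, apply Lemma \ref{lem:committee} to the vertices of $X_1,\dots,X_k$ that exist before stage $n$. Since $256t/k<k$, we obtain a committee $W_n$ and an index $c_n$ such that
\begin{equation}
\label{eqn:stable}
\text{each $x\in X_{c_n}$ added before stage $n$ is preferred to $W_n$ by fewer than $k$ voters.}
\end{equation}
Write $y_j^n=y(n,j,W_n)$. Color each pair $n<n'$ from $\{2,\dots,N\}$ with the set
\[\{(i,j,\ell)\in[t]\times[k]\times[k]:y_j^n\prec_iy_\ell^{n'}\}.\]
There are at most $2^{k^4}$ colors, so there is a homogeneous set $n_1<\dots<n_{2k+1}$. Let $n=n_{2k+1}$, and for $j\in[k]$ define
\[z_j=y_j^{n_{2j-1}},\qquad v_j=y_j^{n_{2j}},\qquad w_j=y_j^{n}.\]

Let $x$ be the vertex added to $X_{c_n}$ at stage $n_{2k}$ for the tuple $(z_1,\dots,z_k)$. Each $v_j$ was added before $x$ and is different from $z_1,\dots,z_k$, so it is not adjacent to $x$. Hence there is an index $i(j)\in[t]$ with $v_j\prec_{i(j)}m_{i(j)}(x)$. In particular,
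\begin{equation}
\label{eqn:first}
v_j\prec_{i(j)}z_\ell\qquad\text{for all }j,\ell\in[k].
\end{equation}

We first claim that $i(1),\dots,i(k)$ are distinct. Suppose that $i(j)=i(\ell)=i$ with $j<\ell$. By (\ref{eqn:first}), $v_j\prec_iz_\ell$. The pairs $n_{2j}<n_{2\ell-1}$ and $n_{2j-1}<n_{2\ell}$ have the same color, so $z_j\prec_iv_\ell$. But (\ref{eqn:first}) also gives $v_\ell\prec_iz_j$, a contradiction.

We next claim that each voter $i=i(j)$ prefers $x$ to $W_n$. By (\ref{eqn:first}), $v_j\prec_iz_j$. The pairs $n_{2j-1}<n_{2j}$ and $n_{2j}<n$ have the same color, so $w_j\prec_iv_j$. Every $x'\in W_n$ is adjacent to $w_j$, and therefore
\[m_i(x')\preceq_iw_j\prec_iv_j\prec_im_i(x).\]
This proves the claim.

Thus $k$ distinct voters prefer $x$ to $W_n$. Since $x\in X_{c_n}$ was added before stage $n$, this contradicts (\ref{eqn:stable}). Hence $\bx(G)\ge k^2/512$. Taking $k=\lfloor a/2\rfloor$ and applying Theorem \ref{thm:EJ} gives the last assertion of the theorem.
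\end{proof}

\section{Conclusion}

We have determined the order of $b(k,\Delta)$ when $\Delta\le2^k$. Beyond this point, the probability that the Poisson sample in Lemma \ref{lem:harris} is too large eventually exceeds the main term, and Lemma \ref{lem:halving} loses two logarithmic factors. We do not know whether any loss is necessary.

\begin{question}
Is there a constant $C$ such that $b(k,\Delta)=\Theta(k\log\Delta)$ for all large $\Delta$ and all $k$ with $C\log\log\Delta\le k\le\Delta$?
\end{question}

In the graphs of Theorem \ref{thm:acyclic_intro}, the coloring that we use has long two-colored paths. A \emph{star coloring} is a proper coloring with no two-colored path on four vertices. Every star coloring is acyclic, so Theorem \ref{thm:EJ} applies to it, but our construction does not show that the resulting bound is sharp.

\begin{question}
Does every graph that has a star coloring with $s$ colors have boxicity $s^{1+o(1)}$ at most?
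\end{question}

\end{document}
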